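# The Vlasov–Boltzmann equation for interacting fermions in a static random medium

Claude

*Autonomous unpublished manuscript*

**Abstract.** We derive the semiconductor Boltzmann equation, with self-consistent force and elastic impurity scattering, from the many-body Schrödinger equation. The model consists of lattice fermions at positive density in dimension $d\ge3$, with weak static Gaussian disorder and a smooth mean-field pair interaction of order one. Convergence holds almost surely in the disorder. It holds for all times in slab geometry, and in general up to the first time at which the limiting force field refocuses a Fermi surface. Following Chen and Rodnianski, we treat the self-consistent field as an a priori bounded external field. We then show that disorder averaging holds simultaneously for a class of fields large enough to represent the full many-body dynamics.

## 1. Introduction

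### 1.1 The problem

Let $d\ge3$ and $\mathbb T=\mathbb R/2\pi\mathbb Z$. Integrals over tori use the Haar probability measure. For an integer $L\to\infty$ put
$$\varepsilon=2\pi/L,\qquad \Lambda=\varepsilon\mathbb Z^d/2\pi\mathbb Z^d\subset\mathbb T^d,\qquad n=L^d .$$
The plane waves $e_k(x)=n^{-1/2}e^{ik\cdot x/\varepsilon}$, $k\in\Lambda$, form an orthonormal basis of $\ell^2(\Lambda)$. For $a\in C^\infty(\mathbb T^{2d})$ define $\mathrm{Op}(a)e_k=a(\cdot,k)e_k$. Let $E(k)=-\sum_j\cos k_j$ and $v=\nabla E$, so that $\mathrm{Op}(E)$ is nearest-neighbour hopping.

Fix $g>0$ and real $u,w\in C^\infty(\mathbb T^d)$ with $w$ even. Let $(\omega_x)_{x\in\Lambda}$ be independent centred Gaussians of variance $g$. On $\bigwedge^N\ell^2(\Lambda)$ consider
$$H_N=\sum_{j=1}^N h_j+\frac1N\sum_{i<j}w(x_i-x_j),\qquad h=\mathrm{Op}(E)+u+\sqrt\varepsilon\,\omega,\qquad \Psi_t=e^{-itH_N/\varepsilon}\Psi_0 .$$
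We assume $N\ge\varrho n$ for a fixed $\varrho>0$. In lattice units the disorder has strength $\lambda=\sqrt\varepsilon$, times and lengths are of order $\lambda^{-2}$, and the interaction is a Kac potential of total strength of order one.

The expected limit is the standard kinetic equation for electrons in an impure crystal:
$$\partial_tf+v(k)\cdot\nabla_xf-\nabla_x\varphi\cdot\nabla_kf=Qf,\tag{1}$$
$$\varphi=u+w*\rho_f,\qquad\rho_f=\int f\,dk.\tag{2}$$
Here $Q=Q^+-\nu$, where
$$Q^+f(x,k)=2\pi g\int\delta(E(k)-E(k'))f(x,k')\,dk',\qquad \nu=Q^+1 .$$
The problem is to derive (1)–(2) from $H_N$.

### 1.2 Previous results

*Disorder without interaction.* The linear Boltzmann equation without a force term was derived by Spohn [Sp77] for short times and by Erdős and Yau [EY] for all times. Lattice results and self-averaging are due to Chen [Ch] and Butz [Bu], and the free Fermi gas is treated in [CS]. Diffusive times are reached in [ESY, He, BDH]. Random potentials that decorrelate in time are treated in [PV].

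*Interaction without disorder.* The Vlasov equation was derived by Narnhofer and Sewell [NS] and Spohn [Sp81]. Stronger approximations are in [BPS, CLS]. These arguments rely on semiclassical regularity of the one-body dynamics, which is not available for a potential varying randomly from site to site.

*Both together.* Chen and Rodnianski [CR] treat a homogeneous gas in Hartree–Fock approximation, with a disorder-averaged mean field of size $O(\lambda^2)$. Their limit equation is linear and has no force term. Acuña Flores, Henheik, Lemm and Toniolo [AHLT] treat a many-body Anderson model with a short-range interaction weak enough to be negligible on the time scale considered. They prove diffusive bounds and do not derive a Boltzmann equation.

To my knowledge, (1)–(2) has not previously been derived for static disorder, either from the many-body dynamics or from the Hartree equation. The derivation of fermion–fermion collisions (see [MNST]) is a different problem. Such collisions vanish in our scaling.

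### 1.3 Results

For $\varphi\in C([0,T];C^\infty(\mathbb T^d))$, let $\Phi_{t,s}$ be the flow of $\dot x=v(k)$, $\dot k=-\nabla\varphi$ from time $s$ to time $t$. Let $q_{t,s}$ be its position component and put $\Phi_t=\Phi_{t,0}$. The vector fields $R_{ab}=v_a\partial_{k_b}-v_b\partial_{k_a}$ are tangent to the Fermi surfaces $\{E=\text{const}\}$.

**Definition.** The field $\varphi$ has a *focal return* at time $t$ if, for some $s\in[0,t)$, the following hold at some point $(x,k)$:

1. $q_{t,s}=x$;
2. the matrix $D_{(x,k)}(q_{t,s}-x)$ has rank at most one;
3. $R_{a_1b_1}\cdots R_{a_mb_m}q_{t,s}=0$ for all $m\ge1$ and all indices.

Thus a Fermi surface of particles leaving $x$ comes back to $x$, to infinite order.

Let $f_0\in L^\infty\cap H^\sigma(\mathbb T^{2d})$, $\sigma>1/4$, be a probability density. By Lemma 4 below, (1)–(2) has a unique global solution $f$. Let $\varphi^*$ be its field, and let $T_*$ be the infimum of the focal return times of $\varphi^*$, with $T_*=\infty$ if there are none.

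**Theorem 1.** Let $\Psi_0$ be deterministic Slater determinants whose one-particle projections $\gamma_0$ satisfy
$$N^{-1}\mathrm{Tr}(\mathrm{Op}(a)\gamma_0)\to\int af_0\qquad\text{for all smooth }a.\tag{3}$$
Let $T<T_*$. Then almost surely, for all smooth $a$,
$$\sup_{0\le t\le T}\Big\|\Big(\frac1N\sum_{j=1}^N\mathrm{Op}(a)_j-\int af_t\Big)\Psi_t\Big\|\longrightarrow0 .$$
In particular, for every $r$ the normalized $r$-particle Wigner function converges weakly to $f_t^{\otimes r}$.

**Theorem 2.**

- (a) $T_*$ is bounded below by a positive constant depending only on $d$ and $\|u\|_{C^2}+\|w\|_{C^2}$.
- (b) For every $T$ there is $c=c(T,d)>0$ such that $\|u\|_{C^3}+\|w\|_{C^3}\le c$ implies $T_*>T$.
- (c) If $u$ and $f_0$ do not depend on $x_1,x_2$, then $T_*=\infty$ for every $w$.

These bounds do not depend on $g$, so the time interval may contain any fixed number of mean free times. For $d=3$, case (c) is the slab geometry of a one-dimensional device.

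No commutator bounds are imposed on $\gamma_0$. For example, the Fermi sea $1(\mathrm{Op}(E)+u_0\le\mu)$ of a smooth trap $u_0$ is admissible whenever $\mu$ is a regular value in the range of $E+u_0$. We also obtain the limit from the Hartree and Hartree–Fock equations (Corollary 14).

I do not prove a rate of convergence, and I claim nothing beyond $T_*$. Some restriction is to be expected: Bloch oscillations in a constant field return each particle to the same impurities, which should create memory.

### 1.4 Method

The key idea of [CR] is to freeze the self-consistent field. One regards it as a time-dependent external source obeying only a priori bounds, and replaces resolvent estimates by stationary phase estimates that need no time regularity of that source. We push this idea through three steps.

1. We prove the Boltzmann limit in a prescribed force field (Sections 3–4).
2. The Pauli bound $\|\gamma_0\|\le1$ makes deviations from the disorder average have probability $e^{-c\varepsilon^{-2}}$. Only $\exp(\varepsilon^{-5/4-o(1)})$ fields need to be distinguished. The limit therefore holds even for fields that depend on the disorder (Section 5).
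3. The state $\Psi_t$ is close to a superposition of Slater determinants driven by such fields, with total weight $\exp(\varepsilon^{-5/4-o(1)})$. Exponentially small errors survive this superposition (Section 6).

Several further ideas are borrowed. The use of the noncommutative Khintchine inequality for the Anderson model is due to Black, Drogin and Hernández (see [BDH]). An approximate semigroup property is used in [He]. Lemma 9 is a sewing argument from rough path theory [FPM]. The reduction to one crossing by independent copies follows [BBvH]. Lemma 15 is a localized Hubbard–Stratonovich formula.

Below, constants may depend on the fixed data and on $T$, but not on $\varepsilon$. We write $\|\cdot\|$ for the operator or Hilbert space norm, and $\langle\theta\rangle=1+|\theta|$.

## 2. The kinetic equation

### 2.1 Well-posedness

The operator $Q$ is not smooth at the critical energies, so uniqueness needs an argument. Put
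$$|a|_{s,p}=\|a\|_{L^\infty}+\sup_{z\neq0}|z|^{-s}\|a(\cdot+z)-a\|_{L^p}.$$

**Lemma 3.** The operator $Q$ is bounded and self-adjoint on $L^2$. It is bounded for $|\cdot|_{s,p}$ if $2\le p\le4$ and $0<s<1-1/p$.

*Proof.* Let $E_*b(x,e)=\int\delta(E(k)-e)b(x,k)\,dk$, so that $Q^+b=2\pi g\,(E_*b)(x,E(k))$. Take a dyadic partition of unity $\chi_r(k)$, supported in the shells $|v|\asymp r$, with $|\nabla\chi_r|\lesssim1/r$. Let $1_r$ be the indicator of the shell.

The critical points of $E$ are nondegenerate. Hence the shell has measure $\lesssim r^3$, and $E_*1_r\lesssim r^{d-2}\lesssim r$ by the coarea formula. In particular $\nu$ is bounded. This proves the first claim and boundedness on $L^\infty$. It also shows that composition with $E$ is bounded on $L^p$ and $W^{1,p}$.

Hölder's inequality and the identity $\partial_eE_*b=E_*\,\mathrm{div}_k(bv/|v|^2)$ give
$$\|Q^+(\chi_rb)\|_{L^p}\lesssim r^{1-1/p}\|1_rb\|_{L^p},$$
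$$\|\nabla Q^+(\chi_rb)\|_{L^p}\lesssim r^{-1/p}\|\nabla b\|_{L^p}+r^{2/p-1}\|b\|_{L^\infty}.$$
Let $|a|_{s,p}\le1$ and $0<y<1$. For $r\ge\sqrt y$, let $a_r$ be the mollification of $a$ at scale $y/r$. Then $\|a-a_r\|_{L^p}\lesssim(y/r)^s$ and $\|\nabla a_r\|_{L^p}\lesssim(y/r)^{s-1}$. With $b=\sum_{r\ge\sqrt y}Q^+(\chi_ra_r)$ we obtain
$$\|Q^+a-b\|_{L^p}+y\|\nabla b\|_{L^p}\lesssim\sum_{r\ge\sqrt y}\big(y^sr^{1-1/p-s}+yr^{2/p-1}\big)+\sum_{r<\sqrt y}r^{1+2/p}\lesssim y^s,$$
because $s<1-1/p\le1/2+1/p$. Thus $|Q^+a|_{s,p}\lesssim1$. Finally, $|\cdot|_{s,p}$ is an algebra norm and $\nu=Q^+1$. ∎

For a prescribed $\varphi$, equation (1) says that $F_t=f_t\circ\Phi_t$ solves
$$\partial_tF=\mathcal L_tF,\qquad\mathcal L_tF=\big(Q(F\circ\Phi_t^{-1})\big)\circ\Phi_t.\tag{4}$$
The operators $\mathcal L_t$ are bounded, self-adjoint and strongly continuous on $L^2$. So (1) has a unique $L^2$ solution $f^\varphi$, and it preserves positivity and mass. By Lemma 3 and the Dyson series, the norms $|\cdot|_{s,p}$ are propagated, with constants controlled by $\sup_t\|\varphi\|_{C^2}$.

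**Lemma 4.** For every $T$, exactly one $\varphi\in C([0,T];C^\infty)$ satisfies $\varphi=u+w*\rho_{f^\varphi}$.

*Proof.* Fix $1/4<s<\min(\sigma,1/2)$. Lemma 3 with $p=2$ and an index slightly above $s$ shows that $f^\varphi$ is bounded in $H^s$.

Let $a_r$, $r\le t$, solve the backward adjoint equation for a second field $\tilde\varphi$, with $a_t=\psi$. Since $1-s<3/4$, Lemma 3 with $p=4$ gives $\|a_r\|_{H^{1-s}}\le C\|\psi\|_{C^1}$. These regularities justify, by mollification, the identity
$$\int\psi\,(f_t^\varphi-f_t^{\tilde\varphi})=\int_0^t\big\langle\nabla_ka_r,\ \nabla(\tilde\varphi-\varphi)f_r^\varphi\big\rangle_{H^{-s},H^s}\,dr .$$
Taking for $\psi$ the translates of $w$ and of its derivatives gives
$$\|w*(\rho_{f^\varphi}-\rho_{f^{\tilde\varphi}})(t)\|_{C^2}\le C\int_0^t\|\varphi-\tilde\varphi\|_{C^2}\,dr .$$
The map $\varphi\mapsto u+w*\rho_{f^\varphi}$ has range bounded in every $C^r$. Picard iteration and Gronwall's inequality finish the proof. ∎

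### 2.2 Returns

*Proof of Theorem 2.* With constants depending only on $\sup_t\|\varphi\|_{C^2}$,
$$q_{t,s}-x=(t-s)\big(v(k)+O(t-s)\big),\qquad\partial_kq_{t,s}=(t-s)\big(\nabla^2E(k)+O(t-s)\big).$$
If $t-s$ is small, condition 1 forces $k$ to lie near a critical point of $E$. Then $\partial_kq_{t,s}$ is invertible, contradicting condition 2. So every focal return has $t-s\ge\delta_1>0$. Since $\|\varphi^*(t)\|_{C^r}\le\|u\|_{C^r}+\|w\|_{C^r}$, this proves (a).

Conditions 1–3 are closed, so we also obtain the following fact:
$$\text{if }\varphi\text{ has a focal return in }[0,T],\text{ then it has an earliest one.}\tag{5}$$

Suppose (b) fails. By compactness and $C^2$ convergence of the flows, the free flow $q=x+(t-s)v(k)$ satisfies condition 2, and condition 3 for $m\le2$, at some point with $t>s$. By condition 2 at least two of the $\cos k_j$ vanish, say for $j=1,2$. At such a point $R_{12}^2\sin k_1=-\sin^2k_2\sin k_1\ne0$, a contradiction.

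In case (c), uniqueness shows that $\varphi^*$ does not depend on $x_1,x_2$. Hence $q_j-x_j=(t-s)\sin k_j$ for $j=1,2$. Condition 2 gives $\cos k_1\cos k_2=0$, so $v(k)\neq0$. By condition 3 and analyticity, $\sin k_1$ is constant on the Fermi surface near $k$. That surface is then locally a hyperplane $k_1=\text{const}$, which is impossible. ∎

**Lemma 5.** If $\varphi$ has no focal return in $[0,T]$, then the set
$$\{(s,x,k):\ q_{t,s}(x,k)=x\text{ for some }t\in(s,T]\}$$
has measure zero.

*Proof.* Write $z=(x,k)$ and extend $\varphi$ continuously to all times. The function $q$ and all its $z$-derivatives are $C^1$ in $(t,s,z)$.

Discard the trajectories on which $v$ vanishes at some time. For fixed $s$ they form a Lipschitz image of a set of dimension $d+1<2d$. At any remaining solution of $q_{t,s}=x$, the vector $v'=\partial_tq$ is nonzero. By the implicit function theorem, these solutions lie on countably many $C^1$ graphs $t=\tau(s,z)$.

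If the lemma fails, then for one such graph $q_{\tau,s}(z)=x$ and $s<\tau\le T$ on a set $\Sigma$ of positive measure. The gradient of a $C^1$ function vanishes almost everywhere on its zero set. With $A=\partial_xq$ and $B=\partial_kq$, we therefore have, almost everywhere on $\Sigma$,
$$A-1=-v'(\nabla_x\tau)^T,\qquad B=-v'(\nabla_k\tau)^T,\qquad -Av+B\nabla\varphi=-v'\partial_s\tau .$$
This gives condition 2, and it shows that $v$ is parallel to $v'$.

The flow is symplectic, so $AB^T=-(A\nabla_k\tau)v'^T$ is symmetric. Hence $A\nabla_k\tau$ is parallel to $v'$, and by the first identity so is $\nabla_k\tau$. Thus $R_{ab}\tau=0$ almost everywhere on $\Sigma$.

Consequently, if a $C^1$ function $F(t,s,z)$ vanishes at $t=\tau$ almost everywhere on $\Sigma$, so does $R_{ab}F$. Induction gives condition 3 almost everywhere on $\Sigma$. This produces a focal return, a contradiction. ∎

## 3. The propagator without disorder

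In Sections 3 and 4, the $\varphi^\varepsilon$ are deterministic real fields, piecewise continuous in time, and $\varphi\in C([0,T];C^\infty)$. We assume that, along some sequence $\varepsilon\to0$,
$$\sup_t\|\varphi^\varepsilon(t)-\varphi(t)\|_{C^r}\to0\quad\text{for every }r.\tag{6}$$
Let $U_0(t,s)$ be the unitary propagator of $\varepsilon^{-1}(\mathrm{Op}(E)+\varphi^\varepsilon(t))$, and put $U_0(t)=U_0(t,0)$.

We use the elementary semiclassical calculus (compare [Zw]). Here it follows from Fourier series and the relation $e^{im\cdot k}e^{i\xi\cdot x}=e^{i\varepsilon m\cdot\xi}e^{i\xi\cdot x}e^{im\cdot k}$ between the corresponding operators. Uniformly on bounded subsets of $C^\infty$, the operator $\mathrm{Op}(a)$ is bounded, $\mathrm{Op}(a)^*=\mathrm{Op}(\bar a)+O(\varepsilon)$, and
$$\mathrm{Op}(a)\mathrm{Op}(b)=\sum_{|\alpha|<J}\frac{(-i\varepsilon)^{|\alpha|}}{\alpha!}\mathrm{Op}(\partial_k^\alpha a\,\partial_x^\alpha b)+O(\varepsilon^J).\tag{7}$$
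Duhamel's formula then gives Egorov's theorem:
$$U_0(t,s)^*\mathrm{Op}(a)U_0(t,s)=\mathrm{Op}(a\circ\Phi^\varepsilon_{t,s}+\varepsilon a_1)+O(\varepsilon^2).\tag{8}$$
Here $\Phi^\varepsilon$ is the flow of $\varphi^\varepsilon$, which converges to $\Phi$ in $C^\infty$. The symbol $a_1$ is bounded in $C^\infty$ and supported in $\operatorname{supp}(a\circ\Phi^\varepsilon_{t,s})$. In the same way, for bounded $\theta$,
$$U_0(t,t-\varepsilon\theta)=\mathrm{Op}\big(e^{-i\theta(E+\varphi(t))}\big)+o(1).\tag{9}$$

**Lemma 6.** Write $t-s=\varepsilon\theta$. The bound
$$|\langle\delta_x,U_0(t,s)\mathrm{Op}(b)\delta_y\rangle|\le C_b\langle\theta\rangle^{-3/2}$$
holds in each of the following cases:

- (a) $x=y$, $b$ lies in a bounded subset of $C^\infty$, and $|t-s|\le\delta_0$, where $\delta_0>0$ does not depend on $b$;
- (b) $x,y$ are arbitrary, $b=\chi(k)$ is supported in $\{\det\nabla^2E\ne0\}$, and $|t-s|\le\delta_\chi$ for some $\delta_\chi>0$.

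*Proof.* For small $|t-s|$, the method of characteristics solves
$$\partial_tS+E(k+\nabla_xS)+\varphi^\varepsilon=0,\qquad S|_{t=s}=0 .$$
The solution is periodic in $(x,k)$ and is $O(|t-s|)$ in every $C^r$. The equation then gives $\nabla_kS=-(t-s)(v(k)+O(|t-s|))$ in every $C^r$.

The operator $\mathrm{Op}(E)$ is a combination of shifts by $\varepsilon$. Applying it to $e^{iS/\varepsilon}Ae_k$ and expanding by Taylor's formula yields the usual WKB transport equations along $v(k+\nabla_xS)$. Solve these successively for $A=\sum_{j\le d+2}\varepsilon^jA_j$, with $A|_{t=s}=b$. No time derivative of $\varphi^\varepsilon$ occurs. The amplitude $A$ is bounded in $C^\infty$. Since $k$ is only a parameter, in case (b) it vanishes for $k\notin\operatorname{supp}\chi$. By unitarity,
$$U_0(t,s)\mathrm{Op}(b)e_k=e^{iS/\varepsilon}Ae_k+O(\varepsilon^{d+2})\quad\text{in }\ell^2 .$$

By Poisson summation, the matrix element equals
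$$\sum_{m\in\mathbb Z^d}\int e^{i(k\cdot(x-y+2\pi m)+S)/\varepsilon}A\,dk+O(\varepsilon^2).$$
For small $\delta_0$, integration by parts shows that the terms with $|x-y+2\pi m|\ge1$ sum to $O(\varepsilon^2)$. At most one term remains. Its phase is $\theta\psi(k)$, where
$$\nabla\psi=\frac{x-y+2\pi m}{t-s}-v(k)+O(|t-s|).$$
In both cases $|\nabla\psi|+|\det\nabla^2\psi|\ge c$ on the support of $A$, and all derivatives of $\psi$ of order at least two are bounded. Stationary phase gives $O(\langle\theta\rangle^{-d/2})$. Finally, $\varepsilon^2\lesssim\langle\theta\rangle^{-3/2}$. ∎

Define $\Gamma_x:\ell^2(\Lambda)\to L^2[0,T]$ by $(\Gamma_x\psi)(t)=\varepsilon^{-1/2}(U_0(t)\psi)(x)$. The kernel of $\Gamma_x\Gamma_x^*$ is $\varepsilon^{-1}\langle\delta_x,U_0(t,s)\delta_x\rangle$. Apply Lemma 6(a) and Schur's test on intervals of length $\delta_0$. Together with unitarity this gives, for every interval $I\subset[0,T]$,
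$$\|\Gamma_x\|\le C,\qquad\varepsilon\sum_x\Gamma_x^*1_I\Gamma_x=|I|.\tag{10}$$

## 4. The Boltzmann limit in a prescribed field

Put $\mathrm{tr}=n^{-1}\mathrm{Tr}$, and for random operators put $\|B\|_p=(\mathbb E\,\mathrm{tr}|B|^p)^{1/p}$. These norms are unitarily invariant and obey Hölder's inequality. Also $\|\mathrm{Op}(a)\|_2\to\|a\|_{L^2}$. Unnormalized Schatten norms are written $\|\cdot\|_{S^p}$.

Let $U(t)$ be the propagator from time $0$ of $\varepsilon^{-1}(\mathrm{Op}(E)+\varphi^\varepsilon(t)+\sqrt\varepsilon\,\omega)$.

**Theorem 7.** Assume (6), and assume that $\varphi$ has no focal return in $[0,T]$. Let $\gamma$ be deterministic operators with $\|\gamma\|\le C$ and $\mathrm{tr}(\mathrm{Op}(a)\gamma)\to\int af_0$ for all smooth $a$. Then, uniformly in $t\le T$,
$$\mathbb E\,\mathrm{tr}\big(\mathrm{Op}(a)U(t)\gamma U(t)^*\big)\to\int af_t^\varphi .$$

Write $U(t)=U_0(t)\Omega([0,t])$. Here $\Omega(I)$ is the propagator over the interval $I$ of
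$$V(t)=\varepsilon^{-1/2}\sum_x\omega_xP_x(t),\qquad P_x(t)=U_0(t)^*|\delta_x\rangle\langle\delta_x|U_0(t).$$
Define
$$X(I)=\int_IV(t)\,dt=\sqrt\varepsilon\sum_x\omega_x\Gamma_x^*1_I\Gamma_x,\qquad Y(I)=\iint_{s,t\in I,\ s<t}V(t)V(s)\,ds\,dt .$$
Then $Y=\frac12X^2+iZ$ with $Z$ self-adjoint. For deterministic $B$,
$$\mathbb E[V(t)BV(s)]=\frac g\varepsilon\,U_0(t)^*\,\mathrm{diag}\big[U_0(t)BU_0(s)^*\big]\,U_0(s),\tag{11}$$
where $\mathrm{diag}$ denotes the diagonal part in the position basis.

### 4.1 Short time steps

**Lemma 8.** Let $|I|\le\delta_0$, let $p\ge1$, let $B_s$ be deterministic, and let $D\subset I^2$ be measurable. Then:

- (a) $\|X(I)\|_p\le C(p|I|)^{1/2}$;
- (b) $\|\int_IV(s)B_s\,ds\|_2^2\le C\int_I\|B_s\|_2^2\,ds$;
- (c) $\|\iint_D(V(t)V(s)-\mathbb EV(t)V(s))\|_2^2\le C|D|$;
- (d) $\|\mathbb EY(I)\|+\|Y(I)\|_2\le C|I|$.

*Proof.* By (10), $\|\mathbb EX(I)^2\|\le C|I|$. For self-adjoint Gaussian series, the noncommutative Khintchine inequality [Bz] states that $\mathbb E\,\mathrm{tr}X^{2m}\le(2m-1)!!\,\|\mathbb EX^2\|^m$. This gives (a).

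By Lemma 6(a),
$$\varepsilon^{-1}\Big\|\sum_xP_x(t)P_x(s)\Big\|\le\kappa_\varepsilon(t-s):=C\varepsilon^{-1}\langle(t-s)/\varepsilon\rangle^{-3/2},$$
and $\int\kappa_\varepsilon\le C$. This gives the bound on $\mathbb EY$. Expanding the square and using Schur's test gives (b).

For (c), put $A_{xy}=\iint_DP_x(t)P_y(s)$. By Wick's rule and Cauchy–Schwarz, the left side is
$$\frac{g^2}{\varepsilon^2}\sum_{x,y}\mathrm{tr}\big(A_{xy}A_{xy}^*+A_{xy}A_{yx}^*\big)\le\frac{2g^2}{\varepsilon^2}\sum_{x,y}\mathrm{tr}A_{xy}A_{xy}^* .$$
By cyclicity of the trace, the sums over $x$ and $y$ separate. The result is at most $C\iint_D\iint_D\kappa_\varepsilon(t-t')\kappa_\varepsilon(s-s')\le C|D|$. The rest of (d) follows from (c). ∎

**Lemma 9.** For $|I|\le\delta_0$, the unitary $\Xi(I)=e^{-iX(I)}e^{-iZ(I)}$ satisfies $\|\Omega(I)-\Xi(I)\|_1\le C|I|^{3/2}$.

*Proof.* Taylor's formula, Hölder's inequality and Lemma 8 give
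$$\begin{aligned}\|\Xi-1+iX+Y\|_1&\le\|X\|_3^3+\|X\|_2\|Z\|_2+\|Z\|_2^2\le C|I|^{3/2},\\ \|\Xi-1+iX\|_2&\le\|X\|_4^2+\|Z\|_2\le C|I|.\end{aligned}\tag{12}$$
Split $I$ into its earlier half $I_-$ and its later half $I_+$. Then $X=X_++X_-$ and $Y=Y_++Y_-+X_+X_-$. Also
$$\Xi_+\Xi_-=\Xi_++\Xi_--1+(\Xi_+-1)(\Xi_--1).$$
So (12) yields $\|\Xi_+\Xi_--\Xi\|_1\le C|I|^{3/2}$.

By unitary invariance, $\Delta(I)=\|\Omega(I)-\Xi(I)\|_1$ satisfies
$$\Delta(I)\le\Delta(I_+)+\Delta(I_-)+C|I|^{3/2}.$$
Iterate this $m$ times. For fixed $\varepsilon$ we have $\Delta(J)\le C_\varepsilon|J|^2$, so the sum over the $2^m$ smallest intervals tends to zero as $m\to\infty$. What remains is at most $C|I|^{3/2}\sum_j2^{-j/2}$. ∎

### 4.2 One contraction

Let $B=(B_\varepsilon)$ be a deterministic family, bounded in operator norm. We say that $B$ *has symbol* $c\in L^\infty(\mathbb T^{2d})$ if
$$\limsup_{\varepsilon\to0}\|B-\mathrm{Op}(b)\|_2\le\|c-b\|_{L^2}\quad\text{for every smooth }b.$$
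By (7), such families form a $*$-algebra $\mathcal A$, and symbols multiply.

Put $\eta_{IJ}(B)=\mathbb E[X(I)BX(J)]$. By Cauchy–Schwarz and (10), $\eta_{IJ}$ is bounded uniformly in $\varepsilon$, both for the operator norm and for $\|\cdot\|_2$.

**Lemma 10.** If $B$ has symbol $b$, then $\eta_{IJ}(B)$ has symbol
$$\int_{I\cap J}\big(Q^+(b\circ\Phi_t^{-1})\big)\circ\Phi_t\,dt .$$
For $|I|\le\delta_0$, the family $\mathbb EY(I)$ has a symbol with real part $\frac12\int_I\nu\circ\Phi_t\,dt$.

*Proof.* By approximation we may take $B=\mathrm{Op}(b)$ with $b$ smooth. After subdividing $I$ and $J$, we may assume that they are closed and that one of two cases holds.

*Case 1: $|t-s|\le\delta_0$ on $I\times J$.* Put $s=t-\varepsilon\theta$ in (11). By (8) and Lemma 6(a), the integrand with respect to $dt\,d\theta$ has norm $O(\langle\theta\rangle^{-3/2})$. For bounded $\theta$, by (7)–(9), it equals $\mathrm{Op}(c_{t,\theta}\circ\Phi_t)+o(1)$, where
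$$c_{t,\theta}(x,k)=g\int e^{i\theta(E(k)-E(k'))}(b\circ\Phi_t^{-1})(x,k')\,dk' .$$
The phases $e^{\pm i\theta\varphi(t,x)}$ have cancelled. Also $\|c_{t,\theta}\|_{L^\infty}\lesssim\langle\theta\rangle^{-3/2}$ by stationary phase. Dominated convergence and integration over $\theta\in\mathbb R$ give the claim. For $\mathbb EY(I)$, take $b=1$ and integrate over $\theta>0$.

*Case 2: $I$ and $J$ are disjoint.* Taking adjoints if necessary, assume that $I$ precedes $J$. The set
$$\mathcal Z=\{(s,z)\in I\times\mathbb T^{2d}:\ q_{s,0}(z)=q_{t,0}(z)\text{ for some }t\in J\}$$
is compact. It is null by Lemma 5, since $\Phi_s$ preserves measure. Given $\kappa>0$, choose a smooth $\zeta_s(z)$ equal to $1$ near $\mathcal Z$, with $\|\zeta\|_{L^2(ds\,dz)}\le\kappa$. Split
$$X(I)=\int_IV(s)\mathrm{Op}(\zeta_s)\,ds+\int_IV(s)\mathrm{Op}(1-\zeta_s)\,ds .$$
By Lemma 8(a) and (b), the first part contributes at most $C\kappa+o(1)$ to $\|\eta_{IJ}(B)\|_1$.

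On the support of $1-\zeta$, the distance between $q_{s,0}$ and $q_{t,0}$ is at least some $r>0$, for all $t\in J$. Let $\beta$ be a smooth bump of radius $r/8$ around $x$, with $\beta(x)=1$. Then
$$|\langle\delta_x,U_0(s)\mathrm{Op}(1-\zeta_s)BU_0(t)^*\delta_x\rangle|\le\big\|U_0(s)^*\beta U_0(s)\,\mathrm{Op}(1-\zeta_s)\,B\,U_0(t)^*\beta U_0(t)\big\| .$$
For small $\varepsilon$, the supports of the symbols on the right have empty intersection. So the right side is $O(\varepsilon^2)$ by (7) and (8), uniformly in $x,s,t$. By (11), the second part contributes $O(\varepsilon)$.

Hence $\|\eta_{IJ}(B)\|_1\to0$. The operator norm is bounded, so $\|\eta_{IJ}(B)\|_2\to0$ as well. ∎

### 4.3 Crossings

**Lemma 11.** Let $X'$ be built from an independent copy of $\omega$. Uniformly over deterministic $B_i$ with $\|B_i\|\le1$,
$$\mathbb E\,\mathrm{tr}\big[X(I_1)B_1X'(I_2)B_2X(I_3)B_3X'(I_4)B_4\big]\to0 .$$

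*Proof.* For an array of operators $F_{xy}$ define the norm
$$[\![F]\!]=\Big(\varepsilon^2n^{-1}\sum_{x,y}\|F_{xy}\|_{S^4}^4\Big)^{1/4}.$$
Insert the formula for $X$ in terms of $\Gamma_x$ and take the expectation. Hölder's inequality bounds the result by $g^2\prod_i[\![\Gamma_xB_i\Gamma_y^*]\!]$. It therefore suffices to prove that $[\![\Gamma_xB\Gamma_y^*]\!]\to0$ uniformly for $\|B\|\le1$. By convexity we may take $B$ unitary.

*Step 1: removing degenerate momenta.* Let $\chi(k)=\prod_j\chi_1(k_j)$, where $1-\chi_1$ consists of two rescaled smooth bumps of width $r$, equal to $1$ near $\pm\pi/2$. The Fourier coefficients of $\chi$ are bounded in $\ell^1$, uniformly in $r$.

Define $\Gamma^\chi_x$ like $\Gamma_x$, with $\mathrm{Op}(\chi)U_0(t)$ in place of $U_0(t)$. Then $\Gamma_x^\chi=\sum_m\hat\chi(m)\Gamma_{x+\varepsilon m}$ is bounded uniformly in $r$. Using $\|F\|_{S^4}^4\le\|F\|^2\|F\|_{S^2}^2$ and (10), we get
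$$[\![\Gamma_x^{1-\chi}B\Gamma_y^*]\!]^4+[\![\Gamma_x^\chi B(\Gamma_y^{1-\chi})^*]\!]^4\le C\,\mathrm{tr}\,\mathrm{Op}(1-\chi)^2\le Cr+o(1).$$
So we may fix $r$. After splitting $[0,T]$ into finitely many pieces, it suffices to treat $A_xBA_y'^*$, where $A_x=1_I\Gamma_x^\chi$, $A'_y=1_J\Gamma_y^\chi$ and $|I|,|J|\le\delta_\chi$.

*Step 2: overlaps.* Put $c_{xy}=\varepsilon\|A_xA_y^*\|_{S^2}^2$ and $G(t,s)=\mathrm{Op}(\chi)U_0(t,s)\mathrm{Op}(\chi)$. Then $c_{xy}=\varepsilon^{-1}\iint_{I^2}|G_{xy}|^2$. Since $\sum_y|G_{xy}|^2\le1$, Minkowski's inequality gives, for any $\Lambda'\subset\Lambda$,
$$\Big(\sum_{y\in\Lambda'}c_{xy}^2\Big)^{1/2}\le\varepsilon^{-1}\iint_{I^2}\sup_{y\in\Lambda'}|G_{xy}(t,s)|\,dt\,ds .$$
Lemma 6(b) gives $|G_{xy}|\le C\langle\theta\rangle^{-3/2}$. Also $\|[e^{ix_j},G]\|\le C\varepsilon\langle\theta\rangle$, so $|G_{xy}|\le C\langle\theta\rangle/\ell$ when $|x-y|>\ell\varepsilon$. Dominated convergence in $\theta$ yields
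$$\sum_yc_{xy}^2\le C,\qquad\sum_{y:\,|x-y|>\ell\varepsilon}c_{xy}^2\le\alpha_\ell^2,\tag{13}$$
where $\alpha_\ell$ is independent of $\varepsilon$ and $\alpha_\ell\to0$ as $\ell\to\infty$. The same holds for the overlaps $c'_{xy}$ of the $A'_y$.

*Step 3.* Put $M_y=BA_y'^*A_y'B^*$. On the Hilbert space $S^2$ of matrices define
$$\mathcal C=\varepsilon\sum_y|M_y\rangle\langle M_y|,\qquad\mathcal SM=\sqrt\varepsilon\,(A_xMA_x^*)_{x\in\Lambda}.$$
By (10), $\|\mathcal S\|\le C$. By (13) and the unitarity of $B$,
$$\mathrm{Tr}\,\mathcal C=\sum_yc'_{yy}\le Cn,\qquad\|\mathcal C\|_{S^2}^2=\sum_{x,y}(c'_{xy})^2\le Cn .$$

The $(x,y)$ block of $\mathcal{SS}^*$ is the map $F\mapsto\varepsilon(A_xA_y^*)F(A_xA_y^*)^*$. It has operator norm $O(\varepsilon)$ and Hilbert–Schmidt norm $c_{xy}$. Separate the blocks with $|x-y|\le\ell\varepsilon$ from the others. This writes $\mathcal{SS}^*=\mathcal N+\mathcal F$ with $\|\mathcal N\|\le C\ell^d\varepsilon$ and $\|\mathcal F\|_{S^2}\le\alpha_\ell\sqrt n$.

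Now $n[\![A_xBA_y'^*]\!]^4=\mathrm{Tr}(\mathcal S^*\mathcal{SC})$. By Cauchy–Schwarz,
$$\big(\mathrm{Tr}\,\mathcal S^*\mathcal{SC}\big)^2\le\mathrm{Tr}\,\mathcal C\cdot\mathrm{Tr}\big((\mathcal N+\mathcal F)\,\mathcal{SCS}^*\big)\le Cn^2(\ell^d\varepsilon+\alpha_\ell).$$
Let $\varepsilon\to0$, then $\ell\to\infty$, and finally $r\to0$. ∎

### 4.4 The Markov property

Put $\mathcal T_I(B)=\mathbb E[\Omega(I)^*B\,\Omega(I)]$. This map contracts every norm $\|\cdot\|_p$.

**Lemma 12.** For $J=[0,t]$, $I=[t,t']$ and $B\in\mathcal A$,
$$\|\mathcal T_{J\cup I}(B)-\mathcal T_J\mathcal T_I(B)\|_1\to0 .$$

*Proof.* A *polynomial over $I$* is a finite sum of words $B_0X(I_1)B_1\cdots X(I_m)B_m$, with $B_i\in\mathcal A$ and fixed intervals $I_i\subset I$. Polynomials are bounded in every $\|\cdot\|_p$ with $p<\infty$.

*Claim.* For any interval $I$ and any $\kappa>0$, there is a polynomial $P$ over $I$ with $\limsup_\varepsilon\|\Omega(I)-P\|_4\le\kappa$.

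By Lemma 9, $\Omega(I)$ is arbitrarily close in $\|\cdot\|_1$ to a finite product of factors $\Xi(I')$. Partition such an $I'$ into consecutive intervals $I_j$ of length at most $\delta$. By Lemma 8(c),
$$\Big\|Y(I')-\sum_{j>l}X(I_j)X(I_l)-\sum_j\mathbb EY(I_j)\Big\|_2\le C\sqrt\delta .$$
By Lemma 10, $Z(I')$ is therefore arbitrarily close to a self-adjoint polynomial of degree two. Recall that $\|e^{-iZ}-e^{-iP}\|_2\le\|Z-P\|_2$ for self-adjoint $Z,P$. Hence $\Omega(I)$ is arbitrarily close in $\|\cdot\|_1$ to a finite product of unitaries $e^{-iP_j}$, with $P_j$ self-adjoint polynomials of degree at most two. Both operators are unitary, so they are also close in $\|\cdot\|_4$.

By Lemma 8(a), $\|P_j\|_p\le Cp$. Thus $\mathbb E\,\mathrm{tr}\,e^{c|P_j|}\le2$ for some $c>0$ independent of $\varepsilon$. Bernstein's weighted approximation theorem (see [Lu]) provides, for all $c',\kappa'>0$, a polynomial $\pi$ with $|e^{-iy}-\pi(y)|\le\kappa'e^{c'|y|}$ on $\mathbb R$. So each $e^{-iP_j}$ can be approximated by polynomials in any $\|\cdot\|_p$ with $p<\infty$. Hölder's inequality proves the claim.

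We have $\Omega(J\cup I)=\Omega(I)\Omega(J)$. The quantity $\mathcal T_J\mathcal T_I(B)$ is obtained from $\mathcal T_{J\cup I}(B)$ by building $\Omega(I)$ from an independent copy of $\omega$. By the claim, we may replace $\Omega(I)$ and $\Omega(J)$ by polynomials. By Wick's rule, the difference is then a sum over a fixed finite set of pairings. Each of them links some $X(I')$, $I'\subset I$, with some $X(J')$, $J'\subset J$.

*Non-crossing pairings.* Evaluate the pairing from the inside out. By Lemma 10, the part enclosed by the linking pair gives some $B'\in\mathcal A$. Since $|I'\cap J'|=0$, the linking contraction of $B'$ tends to zero in $\|\cdot\|_2$. All remaining operations are bounded for that norm.

*Pairings with a crossing.* Give each pair its own independent copy of $\omega$. To bound the norm $\|\cdot\|_1$, test against a deterministic operator of norm at most one. The result has the form in Lemma 11, with random $B_i$ that are independent of $X,X'$ and bounded in every $\|\cdot\|_p$.

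Discard the singular values of the $B_i$ that exceed $\ell$. The discarded part has $p$-norm at most $\|B_i\|_{2p}^2/\ell$, so the error is $O(1/\ell)$. Apply Lemma 11 conditionally on the $B_i$, and then let $\ell\to\infty$. ∎

*Proof of Theorem 7.* By Lemma 9 and (12), for deterministic $B$ and $|I|\le\delta_0$,
$$\big\|\mathcal T_I(B)-B-\eta_{II}(B)+(\mathbb EY(I))^*B+B\,\mathbb EY(I)\big\|_1\le C\|B\|\,|I|^{3/2}.\tag{14}$$
Let $F^\varepsilon_t(a)=\mathrm{tr}(\gamma\,\mathcal T_{[0,t]}\mathrm{Op}(a))$. These functions are equicontinuous in $t$, since $\|\Omega(I)-1\|_1\le C|I|^{1/2}$. They are bounded by $C\|\mathrm{Op}(a)\|_2$. Along a subsequence they therefore converge, uniformly in $t$, to $\int aF_t$, where $F_t$ is bounded and weakly continuous in $L^2$ and $F_0=f_0$.

Lemmas 10 and 12, together with (14), give
$$\int a(F_{t'}-F_t)=\int_t^{t'}\!\!\int F_t\,\mathcal L_sa\;ds+O_a(|t'-t|^{3/2}).$$
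Summing over finer and finer partitions shows that $F$ solves (4). Thus $F_t=f_t^\varphi\circ\Phi_t$, whatever the subsequence. By (8), the quantity in the theorem is $F_t^\varepsilon(a\circ\Phi_t)+o(1)$, which tends to $\int af_t^\varphi$ uniformly in $t$. ∎

## 5. Fields that depend on the disorder

Fix $0<T<T_*$ and put
$$M=\lceil\varepsilon^{-5/4}\rceil,\qquad t_j=jT/M,\qquad\vartheta=T/(M\varepsilon)\asymp\varepsilon^{1/4}.$$
Since $w$ is smooth, we can choose $m_\varepsilon\to\infty$ with $m_\varepsilon=\varepsilon^{-o(1)}$ and $\sum_{|\xi|>m_\varepsilon}|\hat w(\xi)|\le\varepsilon^{d+2}$. Let $\mathcal P$ be the space of real trigonometric polynomials with frequencies $|\xi|\le m_\varepsilon$. Its dimension is $K=\varepsilon^{-o(1)}$. Let $w^\flat\in\mathcal P$ be the Fourier truncation of $w$.

A *step field* is a field $\varphi$ with values in $u+\mathcal P$ that is constant on each $[t_j,t_{j+1})$. Let $U^\varphi(t)$ be the propagator of $\varepsilon^{-1}(\mathrm{Op}(E)+\varphi+\sqrt\varepsilon\omega)$. Put
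$$\gamma^\varphi_t=U^\varphi(t)\gamma_0U^\varphi(t)^*,\qquad\rho[\gamma]=N^{-1}\sum_x\gamma(x,x)\,\delta_x .$$
Given the disorder, a *pseudo-orbit* is a sequence of step fields $\varphi^\varepsilon$, along some sequence $\varepsilon\to0$, such that
$$\max_{j<M}\big\|\varphi^\varepsilon(t_j)-u-w*\rho[\gamma^{\varphi^\varepsilon}_{t_j}]\big\|_{C^r}\to0\quad\text{for every }r.\tag{15}$$

**Proposition 13.** Let $\gamma_0$ be deterministic and satisfy $0\le\gamma_0\le1$, $\mathrm{Tr}\gamma_0=N$ and (3). Almost surely, every pseudo-orbit satisfies, for every smooth $a$,
$$\max_{j\le M}\Big|N^{-1}\mathrm{Tr}\big(\mathrm{Op}(a)\gamma^{\varphi^\varepsilon}_{t_j}\big)-\int af_{t_j}\Big|\to0 .$$

*Proof.* *Uniform concentration.* For a deterministic step field put $F_{\varphi,j}(\omega)=N^{-1}\mathrm{Tr}(\mathrm{Op}(a)\gamma^\varphi_{t_j})$. Varying $\omega_x$ perturbs the Hamiltonian by a rank-one operator. Duhamel's formula and $\|\gamma_0\|\le1$ therefore give
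$$|\partial_{\omega_x}F_{\varphi,j}|\le\frac{2T\|\mathrm{Op}(a)\|}{N\sqrt\varepsilon},\qquad|\nabla_\omega F_{\varphi,j}|^2\le\frac{Cn}{N^2\varepsilon}\le C\varepsilon^2 .$$
Gaussian concentration for Lipschitz functions yields
$$\mathbb P\big(|F_{\varphi,j}-\mathbb EF_{\varphi,j}|>\kappa\big)\le4e^{-c\kappa^2\varepsilon^{-2}}.$$

The step fields with $\|\varphi-u\|_\infty\le\|w\|_\infty+1$ form a ball in a space of dimension $MK$. This ball has an $\varepsilon^2$-net with at most $(C\varepsilon^{-2})^{MK}=\exp(\varepsilon^{-5/4-o(1)})$ points. Changing $\varphi$ by $\varepsilon^2$ changes $U^\varphi$ by at most $T\varepsilon$. A union bound and the Borel–Cantelli lemma give, almost surely,
$$\sup_{\varphi,j}|F_{\varphi,j}-\mathbb EF_{\varphi,j}|\to0,\tag{16}$$
where $\varphi$ ranges over the ball. By density, this holds simultaneously for all smooth $a$.

*Identification of the limit.* Fix a realization satisfying (16), and a pseudo-orbit. For smooth $\psi(x)$ we have $\|[\mathrm{Op}(E),\psi]\|\le C\varepsilon\|\psi\|_{C^1}$. So $t\mapsto w*\rho[\gamma_t^{\varphi^\varepsilon}]$ is uniformly Lipschitz in every $C^r$. By (15) and Arzelà–Ascoli, every subsequence has a further subsequence along which (6) holds for some $\varphi$.

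This is now a fixed sequence of fields, so Theorem 7 applies to the averages in (16), with $\gamma=(n/N)\gamma_0$. Suppose that $\varphi$ has no focal return in $[0,t']$. Then
$$\max_{t_j\le t'}\Big|F_{\varphi^\varepsilon,j}-\int af^\varphi_{t_j}\Big|\to0 .\tag{17}$$
Together with (15), this gives $\varphi=u+w*\rho_{f^\varphi}$ on $[0,t']$. By Lemma 4, $\varphi=\varphi^*$ there.

If $\varphi$ had a focal return in $[0,T]$, by (5) it would have an earliest one, at a time $T'$. The preceding paragraph, applied to every $t'<T'$, gives $\varphi=\varphi^*$ on $[0,T']$. Then $\varphi^*$ has a focal return at $T'<T_*$, which is impossible. So we may take $t'=T$, and (17) is the claim. ∎

**Corollary 14.** Let $\gamma_0$ be as in Proposition 13, and let $\gamma_t$ solve
$$i\varepsilon\partial_t\gamma=[h+w*\rho[\gamma]-\mathcal X,\gamma],$$
where either $\mathcal X=0$ or $\mathcal X(x,y)=N^{-1}w(x-y)\gamma(x,y)$. Almost surely, $N^{-1}\mathrm{Tr}(\mathrm{Op}(a)\gamma_t)\to\int af_t$ uniformly on $[0,T]$.

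*Proof.* We have $\|\mathcal X\|\le N^{-1}\sum_\xi|\hat w(\xi)|=O(\varepsilon^3)$. As above, $w*\rho[\gamma_t]$ is Lipschitz in $t$. Drop $\mathcal X$ and replace the field by the step field $u+w^\flat*\rho[\gamma_{t_j}]$. This changes the Hamiltonian by $O(\varepsilon^{5/4})$ and the propagator by $O(\varepsilon^{1/4})$. These step fields therefore form a pseudo-orbit, and the claim follows at the times $t_j$.

Almost surely $\sqrt\varepsilon\max_x|\omega_x|\le1$ for all small $\varepsilon$. Then the propagator varies by $O(\vartheta)$ between consecutive times $t_j$. ∎

## 6. The many-body dynamics

Fix a realization for which Proposition 13 holds and $\sqrt\varepsilon\max_x|\omega_x|\le1$ for small $\varepsilon$. Thus $\|h\|\le C$. Put
$$H_0=\sum_jh_j,\qquad W=N^{-1}\sum_{i<j}w^\flat(x_i-x_j).$$
Replacing $H_N$ by $H_0+W$ changes $\Psi_t$ by $O(N\varepsilon^{d+1})=o(1)$.

### 6.1 Two preliminary facts

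For a one-particle operator $A$, write $\overline A=N^{-1}\sum_jA_j$. Let $\Theta$ be a normalized Slater determinant with projection $\gamma$, and let $A=A^*$ with $\|A\|\le1$. For real $s$, the arithmetic–geometric mean inequality and Hoeffding's lemma give
$$\langle\Theta,e^{sN\overline A}\Theta\rangle=\det\nolimits_{\mathrm{Ran}\,\gamma}(\gamma e^{sA}\gamma)\le\big(N^{-1}\mathrm{Tr}\,\gamma e^{sA}\big)^N\le e^{s\,\mathrm{Tr}\gamma A+Ns^2/2}.$$
Hence
$$\big\|1\big(|\overline A-N^{-1}\mathrm{Tr}\gamma A|>\kappa\big)\Theta\big\|^2\le2e^{-N\kappa^2/2}.\tag{18}$$

We also need product formulas of high order. For each even $p$, Suzuki's formula [Su] provides real numbers $a_1,b_1,\dots,a_J,b_J$, depending only on $p$, with $\sum a_l=\sum b_l=1$. By the commutator bound of Childs, Su, Tran, Wiebe and Zhu [CSTWZ], for all self-adjoint matrices $H_0,W$,
$$\Big\|\prod_{l=1}^Je^{-ib_l\vartheta W}e^{-ia_l\vartheta H_0}-e^{-i\vartheta(H_0+W)}\Big\|\le C_p\vartheta^{p+1}\sum_{A_i\in\{H_0,W\}}\big\|[A_{p+1},\dots[A_2,A_1]\dots]\big\| .$$

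In our $H_0$ and $W$, the terms involving a given particle have total norm $O(1)$. By induction, each nested commutator is a sum of terms acting on at most $p+2$ particles, with total norm at most $C_pN$. Take $p=4d+6$. The error after $M$ steps is then
$$O(MN\vartheta^{p+1})=O(\varepsilon^{1/2}).\tag{19}$$

### 6.2 One interaction step

**Lemma 15.** Let $\varepsilon$ be small, let $|\beta|\le C\vartheta$, and let $\Theta$ be a normalized Slater determinant with projection $\gamma$. There are finitely many $\zeta\in\mathcal P$ and $c_\zeta\in\mathbb C$ such that
$$\Big\|e^{-i\beta W}\Theta-\sum_\zeta c_\zeta\big(e^{-i(\beta w^\flat*\rho[\gamma]+\zeta)}\big)^{\otimes N}\Theta\Big\|\le e^{-c\varepsilon^{-2}},\qquad\sum_\zeta|c_\zeta|\le N^K,$$
and $\|\zeta\|_{C^r}\le C_r\sqrt\varepsilon\,Km_\varepsilon^r$ for every $r$.

*Proof.* *A scalar approximation.* Put $\kappa=\sqrt\varepsilon$, so that $N\kappa^2\ge c\varepsilon^{-2}$. For real $\alpha$ with $|\alpha|\le N$ let
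$$F(y)=e^{-i\alpha y^2/2}\int_{-2\kappa}^{2\kappa}\sqrt{N/2\pi}\;e^{-N(y-z)^2/2}\,dz .$$
On $|y|\le\kappa$, this differs from $e^{-i\alpha y^2/2}$ by at most $2e^{-N\kappa^2/2}$. Since $\mathrm{Re}\,(N+i\alpha)^{-1}\ge1/(2N)$, a Gaussian integral gives
$$\Big|\int F(y)e^{-isy}dy\Big|\le\int_{-2\kappa}^{2\kappa}e^{-(s+\alpha z)^2/4N}\,dz .$$
The integral of the right side over $s$ is $O(\sqrt N)$. The part with $|s|>3N\kappa$ is $O(\sqrt Ne^{-N\kappa^2/8})$. Fourier inversion and a Riemann sum therefore give a finite sum with
$$\sup_{|y|\le\kappa}\Big|e^{-i\alpha y^2/2}-\sum_sc_se^{isy}\Big|\le e^{-N\kappa^2/10},\qquad|s|\le3N\kappa,\qquad\sum_s|c_s|\le N .\tag{20}$$

*Application to $W$.* Since $w$ is even, $w^\flat(x-y)=\sum_{m=1}^Kw_m\psi_m(x)\psi_m(y)$. Here the $\psi_m$ are the functions $\cos\xi\cdot x$ and $\sin\xi\cdot x$, and the $w_m$ are real and bounded. Put $r_m=N^{-1}\mathrm{Tr}\gamma\psi_m$ and $y_m=\overline{\psi_m}-r_m$. The $y_m$ are commuting multiplication operators, and
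$$W=\text{const}+\sum_j(w^\flat*\rho[\gamma])(x_j)+\frac N2\sum_mw_my_m^2 .$$

Apply (20), with $\alpha=\beta Nw_m$, to each of the $K$ quadratic factors of $e^{-i\beta W}$. Up to a constant phase, $\prod_me^{is_my_m}=(e^{-i\zeta})^{\otimes N}$ with $\zeta=-N^{-1}\sum_ms_m\psi_m$. This gives the stated form and the bounds on $\zeta$ and $\sum|c_\zeta|$.

On configurations where all $|y_m|\le\kappa$, the error is at most $2Ke^{-N\kappa^2/10}$. On the remaining configurations it is at most $1+N^K$, and by (18) the part of $\Theta$ supported there has norm at most $\sqrt{2K}e^{-N\kappa^2/4}$. Since $K\log N=\varepsilon^{-o(1)}$, the lemma follows. ∎

### 6.3 Proof of Theorem 1

Apply the product formula to $\Psi_0$, one factor at a time. Each factor $e^{-ia_l\vartheta H_0}$ maps Slater determinants to Slater determinants. At each factor $e^{-ib_l\vartheta W}$, apply Lemma 15 to every determinant present. This produces a finite tree of Slater determinants.

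At every level of the tree, the sum of the absolute values of the coefficients is at most
$$\mathcal W=N^{KJM}=\exp(\varepsilon^{-5/4-o(1)}).$$
The errors from Lemma 15 add up to at most $JM\,\mathcal W\,e^{-c\varepsilon^{-2}}=o(1)$. Together with (19), this gives, uniformly in $j$,
$$\Psi_{t_j}=\sum_\mu c_{\mu,j}\Theta_{\mu,j}+o(1),\qquad\sum_\mu|c_{\mu,j}|\le\mathcal W .\tag{21}$$

*Every branch is a pseudo-orbit.* Follow a branch, and let $\gamma_j$ be its projection at time $t_j$. Then $\gamma_{j+1}=G_j\gamma_jG_j^*$, where
$$G_j=\prod_{l=1}^Je^{-i(b_l\vartheta\,w^\flat*\rho_{j,l}+\zeta_{j,l})}\,e^{-ia_l\vartheta h}$$
and the $\rho_{j,l}$ are the densities of the intermediate determinants.

We have $\|\zeta_{j,l}\|_{C^r}\le\varepsilon^{1/2-o(1)}=o(\vartheta)$. So each factor of $G_j$ is $1+O(\vartheta)$, and $\rho_{j,l}=\rho[\gamma_j]+O(\vartheta)$ in total variation. Define a step field by
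$$\varphi(t_j)=u+\sum_l\big(b_l\,w^\flat*\rho_{j,l}+\zeta_{j,l}/\vartheta\big).$$
Since $\sum b_l=1$, it equals $u+w*\rho[\gamma_j]+o(1)$ in every $C^r$.

The exponents in $G_j$ add up to $-i\vartheta(\mathrm{Op}(E)+\varphi(t_j)+\sqrt\varepsilon\omega)$. The only nonzero commutators between them come from $\mathrm{Op}(E)$ and a smooth function of $x$, and these are $O(\varepsilon\vartheta^2)$. For self-adjoint $A_l$ we have
$$\Big\|\prod_le^{-iA_l}-e^{-i\sum_lA_l}\Big\|\le\frac12\sum_{l<l'}\|[A_l,A_{l'}]\| .$$
Hence
$$\|G_{j-1}\cdots G_0-U^\varphi(t_j)\|\le CM\varepsilon\vartheta^2=O(\vartheta).$$

All these bounds are uniform over branches. Any choice of one branch for each $\varepsilon$ therefore satisfies (15). Let $\gamma_{\mu,j}$ be the projection of $\Theta_{\mu,j}$. Applying Proposition 13 to the worst branch gives
$$\max_{\mu,j}\Big|N^{-1}\mathrm{Tr}(\mathrm{Op}(a)\gamma_{\mu,j})-\int af_{t_j}\Big|\to0 .\tag{22}$$

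*Summing the branches.* It suffices to treat real $a$. Let $A$ be the self-adjoint part of $\mathrm{Op}(a)$, so that $A=\mathrm{Op}(a)+O(\varepsilon)$. For $\kappa>0$ put $\Pi_j=1(|\overline A-\int af_{t_j}|>2\kappa)$.

By (22) and (18), $\|\Pi_j\Theta_{\mu,j}\|\le2e^{-cN\kappa^2}$ for all $\mu$ and $j$, once $\varepsilon$ is small. By (21),
$$\max_j\|\Pi_j\Psi_{t_j}\|\le2\,\mathcal W\,e^{-cN\kappa^2}+o(1)\to0 .$$
Since $\overline A$ is bounded and $\kappa$ is arbitrary, the theorem holds at the times $t_j$.

Finally, $\|[H_N,\overline A]\|\le C$. So the Heisenberg evolution of $\overline A$ varies by $O(\vartheta)$ in norm on each $[t_j,t_{j+1}]$. The function $t\mapsto\int af_t$ is continuous, and the convergence is therefore uniform on $[0,T]$.

The expectation of $\mathrm{Op}(a_1)_1\cdots\mathrm{Op}(a_r)_r$ in $\Psi_t$ differs from that of $\overline{\mathrm{Op}(a_1)}\cdots\overline{\mathrm{Op}(a_r)}$ by $O(1/N)$. It therefore converges to $\prod_i\int a_if_t$, which is the statement about Wigner functions. ∎
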